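\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=black,linkcolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Corona theorem for the Dirichlet space on the polydisc]{The corona theorem for multipliers of the Dirichlet space on the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the corona theorem for the multiplier algebra of the Dirichlet space on the polydisc, in every dimension and with bounds independent of the number of generators. The complete Pick property, which fails here, is replaced by an averaged form of the iterated kernel test.
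\end{abstract}

\maketitle

\section*{Notation}

\begin{description}
\item[$S$, $R$, $B$] subsets of $[n]=\{1,\dots,n\}$. We put $S^c=[n]\setminus S$ and $z_S=(z_j)_{j\in S}$. The set $\D^\varnothing$ is a point of mass $1$, and empty products equal $1$.
\item[$\partial_S$, $\nabla_S$] $\partial_S=\prod_{j\in S}\partial/\partial z_j$, and $\nabla_Sv$ is the list of the $2^{|S|}$ derivatives of $v$ obtained by choosing $\partial/\partial z_j$ or $\partial/\partial\bar z_j$ for each $j\in S$.
\item[$|\cdot|$, $\|\cdot\|$] the norm of a vector and the norm of a function. The letters $H$, $H_1$, $H_2$ stand for separable Hilbert spaces.
\item[$x\cdot y$] the bilinear pairing $\sum_i x_iy_i$ on $\ell^2$.
\item[$\mathrm dA$] area measure on the unit disc $\D$.
\end{description}

Constants implied by $\lesssim$ and $\asymp$ depend only on $n$ and on the parameter $\alpha$ of the space. In particular, they do not depend on the Hilbert spaces in which functions take values.

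\section{Introduction and main results}

We solve the corona problem for the algebra of pointwise multipliers of the Dirichlet space on the polydisc $\D^n$. The proof also covers a range of weighted Dirichlet spaces and infinitely many generators, and it gives a Wolff type theorem on ideals.

For $n=1$ this analogue of Carleson's theorem \cite{Ca} is due to Tolokonnikov \cite{To}; see also Xiao \cite{Xi}. Infinitely many generators, weighted spaces and ideals were treated in \cite{Tre,KT,BT}. In several variables, Costea, Sawyer and Wick \cite{CSW} proved the corona theorem for the Drury--Arveson space and for other Besov--Sobolev spaces on the ball with complete Pick kernels. They first solve the Bezout equation in the Hilbert space, and then pass to multipliers by the Toeplitz corona theorem \cite{BTV}.

On the polydisc the first of these steps is known for Hardy spaces \cite{Lin,TW}. The second is not available, because the product kernel is not a complete Pick kernel when $n\ge2$. Carleson measures for the Dirichlet space on $\D^n$ were described in \cite{AMPS} for $n=2$, in \cite{MPVZ} for $n=3$, and recently in \cite{PP} for all $n$. As far as we know, the corona problem for its multipliers was open for every $n\ge2$.

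Our way around the Pick property resembles an argument in Treil's paper \cite{Tr}, where a weighted vector-valued estimate is proved in the absence of the reverse H\"older inequality. There the operator is replaced by a positive scalar operator $\mathcal J$. The kernel of $\mathcal J\mathcal J^*$ is then controlled by the Senichkin--Vinogradov test \cite[Lecture VII]{Nik}, which compares the iterated kernel with the kernel itself. We require such a comparison only on average with respect to an auxiliary measure $\nu$; in this form the test is an instance of Schur's. The main point is that one measure $\nu$ can be made to pass the test in all groups of variables at once, both for a given function and for the holomorphic potential of $\nu$ itself. This potential has no zeros, and division by it does the work of the Pick property.

Several other ingredients are borrowed. The use of minimax in corona problems goes back to Amar \cite{Am} and Trent--Wick \cite{TrW}, and the use of the Koszul complex to H\"ormander \cite{Ho}. The sector property \eqref{sector} and the study of multipliers through their slices appear in \cite{AMPS,MPVZ}. Theorem \ref{t:dom} is a substitute for the factorization theorems known in complete Pick spaces \cite{AHMR,JM}, and its self-majorizing potential is in the spirit of Rubio de Francia's construction of weights.

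\subsection{Setup}

\subsubsection{Dirichlet spaces}
Throughout the paper $\alpha=(\alpha_1,\dots,\alpha_n)$ satisfies
\begin{equation}\label{range}
\alpha_j\ge0,\qquad \alpha_1+\dots+\alpha_n<1 .
\end{equation}
Put $\mathrm dA_j=(1-|z|^2)^{\alpha_j}\dd A$ and $A_S=\bigotimes_{j\in S}A_j$. Let $\cD_S(H)$ be the space of holomorphic functions $f:\D^S\to H$ with
\[
\|f\|^2=\sum_{R\subset S}\int_{\D^S}|\partial_Rf|^2\dd A_S<\infty .
\]
We omit $S$ if $S=[n]$, and $H$ if $H=\C$. The space $\cD_S$ is the Hilbert tensor product of the spaces $\cD_{\{j\}}$, $j\in S$. The monomials are orthogonal, and on $\cD$
\[
\|f\|^2\asymp\sum_{m}|\hat f(m)|^2\prod_{j=1}^n(m_j+1)^{1-\alpha_j}.
\]
The classical Dirichlet space of the polydisc corresponds to $\alpha=0$.

\subsubsection{Multipliers}
A holomorphic function $\phi:\D^n\to H$ belongs to $\cM(H)$ if
\[
\|\phi\|_{\cM}=\sup\{\|u\phi\|:\ u\in\cD,\ \|u\|\le1\}<\infty .
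\]
Multipliers of $\cD_S$ are defined in the same way. Thus $\cM=\cM(\C)$ is the multiplier algebra of $\cD$. For $\phi=(\phi_i)\in\cM(\ell^2)$, the inequality $\|\phi\|_\cM\le1$ means that $\sum_i\|\phi_iu\|^2\le\|u\|^2$.

\subsubsection{Kernels and potentials}
For $z\in\D$ and $w\in\overline\D$ let
\[
k_j(z,w)=(1-z\bar w)^{-\alpha_j}\ \text{ if }\alpha_j>0,\qquad
k_j(z,w)=L+\log\frac1{1-z\bar w}\ \text{ if }\alpha_j=0 .
\]
In the first case $|\arg k_j|\le\pi\alpha_j/2$. In the second, $\arg k_j\to0$ uniformly as $L\to\infty$. By \eqref{range} we can fix $L\ge2$ so that $\sum_j\sup|\arg k_j|<\pi/2$. Put
\[
K_j=|k_j|,\qquad J_j(z,w)=|1-z\bar w|^{-1-\alpha_j},
\]
and let $k_S$, $K_S$, $J_S$ be the products of these kernels over $j\in S$. For a finite positive measure $\nu$ on $\overline\D{}^S$ and a function $h\ge0$ on $\D^S$ define
\begin{gather*}
F_\nu(z)=\int k_S(z,w)\dd\nu(w),\qquad K_S\nu(z)=\int K_S(z,w)\dd\nu(w),\\
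J_Sh(z)=\int J_S(z,\zeta)h(\zeta)\dd A_S(\zeta).
\end{gather*}
A function $K_S\nu$ with $\nu\neq0$ is called a \emph{potential}. If some of the variables in a potential are fixed, the result is a potential in the remaining ones. By the choice of $L$,
\begin{equation}\label{sector}
\re F_\nu\asymp|F_\nu|\asymp K_S\nu .
\end{equation}
The coefficient of $(z\bar w)^m$ in $k_j$ is comparable to $(m+1)^{\alpha_j-1}$, so $k_S$ is the reproducing kernel of $\cD_S$ for an equivalent norm. Hence, if $\nu$ has compact support in $\D^S$,
\begin{equation}\label{energy}
\|F_\nu\|^2\asymp\int F_\nu\dd\nu\asymp\int K_S\nu\dd\nu .
\end{equation}

\subsection{Main results}
Put $N=(n+1)(n+2)$.

\begin{thm}\label{t:corona}
Let $\phi\in\cM(\ell^2)$ satisfy $\|\phi\|_\cM\le1$ and $|\phi(z)|\ge\delta>0$ on $\D^n$. Then there is $\psi\in\cM(\ell^2)$ such that
\[
\sum_i\phi_i\psi_i=1,\qquad \|\psi\|_\cM\lesssim\delta^{-N}.
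\]
\end{thm}

\begin{cor}
The polydisc $\D^n$ is dense in the maximal ideal space of $\cM$.
\end{cor}

Indeed, if a character is not in the closure of the point evaluations, its kernel contains $\phi_1,\dots,\phi_r$ with $\inf_{\D^n}\sum|\phi_i|^2>0$. By Theorem \ref{t:corona} the kernel then contains $1$, which is impossible.

Theorem \ref{t:corona} is the case $g\equiv\delta$ of the following result on ideals.

\begin{thm}\label{t:ideal}
Let $\phi\in\cM(\ell^2)$ and $g\in\cM$ have multiplier norms at most $1$, and let $|g|\le|\phi|$ on $\D^n$. Then there is $\psi\in\cM(\ell^2)$ with $\phi\cdot\psi=g^N$ and $\|\psi\|_\cM\lesssim1$.
\end{thm}

We have not tried to optimize $N$. The restriction on $\sum\alpha_j$ is needed for \eqref{sector}, and we do not know whether the theorems hold without it. In particular, we claim nothing about $H^\infty(\D^n)$, the multiplier algebra for $\alpha=(1,\dots,1)$.

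Theorem \ref{t:ideal} rests on two statements. The first says that every vector function in $\cD$ is dominated, in the sense of multipliers, by a scalar function without zeros.

\begin{thm}\label{t:dom}
For every $f\in\cD(H)$ with $\|f\|\le1$ there is $F\in\cD$, without zeros in $\D^n$, such that $\|F\|\lesssim1$ and
\[
\|F^{-1}u\otimes f\|\lesssim\|u\|\qquad\text{for all }u\in\cD(H_1).
\]
\end{thm}

The second solves the equation in the Hilbert space.

\begin{thm}\label{t:div}
Let $\phi$ and $g$ be as in Theorem \ref{t:ideal}. For every $F\in\cD$ there is $u\in\cD(\ell^2)$ with $\phi\cdot u=g^NF$ and $\|u\|\lesssim\|F\|$.
\end{thm}

\section{Proof of the main results}

\subsection{Reduction to Theorems \ref{t:dom} and \ref{t:div}}
We use the following form of the minimax theorem, cf.\ \cite{Fan}.

\begin{lm}\label{l:minimax}
Let $X$ be a compact convex subset of a locally convex space, and let $\Gamma_i:X\to(-\infty,\infty]$ be a family of convex lower semicontinuous functions. Suppose that every finite combination $\sum c_i\Gamma_i$ with $c_i>0$ is nonpositive at some point of $X$. Then there is $x\in X$ with $\Gamma_i(x)\le0$ for all $i$.
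\end{lm}

\begin{proof}
By compactness it is enough to treat a finite family $\Gamma_1,\dots,\Gamma_r$. Let $Y$ be the set of $y\in\R^r$ for which some $x\in X$ satisfies $\Gamma_i(x)\le y_i$ for all $i$. It is nonempty, closed, convex and bounded below in each coordinate, and $Y+[0,\infty)^r\subset Y$. If $0\notin Y$, there are $c_i\ge0$ with $\inf_{y\in Y}\sum c_iy_i>0$. Since $Y$ is bounded below, this persists after a small increase of all the $c_i$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ideal}]
For a large constant $C=C(n,\alpha)$ let
\[
X=\{\psi\in\cD(\ell^2):\ \phi\cdot\psi=g^N,\ \|\psi\|\le C\}.
\]
This set is convex and weakly compact. For a polynomial $p\neq0$ the function $\Gamma_p(\psi)=\|p\psi\|^2-C^2\|p\|^2$ is convex and norm continuous, hence weakly lower semicontinuous.

Take polynomials $p_1,\dots,p_r$ and numbers $c_i>0$, normalized by $\sum c_i\|p_i\|^2=1$. Apply Theorem \ref{t:dom} to $f/\|f\|$, where $f=(1,c_1^{1/2}p_1,\dots,c_r^{1/2}p_r)$, and then apply Theorem \ref{t:div} to the resulting function $F$. The function $\psi=u/F$ satisfies $\phi\cdot\psi=g^N$ and
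\[
\|\psi\|^2+\sum_ic_i\|p_i\psi\|^2=\|F^{-1}u\otimes f\|^2\lesssim\|u\|^2\lesssim\|F\|^2\lesssim1 .
\]
If $C$ is large enough, then $\psi\in X$ and $\sum c_i\Gamma_{p_i}(\psi)\le0$. By Lemma \ref{l:minimax} there is one $\psi\in X$ with $\|p\psi\|\le C\|p\|$ for all polynomials $p$. Polynomials are dense in $\cD$, so $\|\psi\|_\cM\le C$.
\end{proof}

\subsection{The iterated kernel test}
For $z,w\in\overline\D$ write $d(z,w)=|1-z\bar w|$. We have $1-|z|\le d(z,w)\le2$ and $|z-w|\le d(z,w)$. The identity $1-z\bar w=(1-z\bar\zeta)+z(\bar\zeta-\bar w)$ then gives
\[
d(z,w)\le d(z,\zeta)+d(\zeta,w).
\]
Note that $K_j=d^{-\alpha_j}$ if $\alpha_j>0$, and $K_j\asymp1+\log(2/d)$ if $\alpha_j=0$.

\begin{lm}\label{l:kernel}
For $z,w\in\D$,
\begin{equation}\label{JJ}
\int_\D J_j(z,\zeta)J_j(w,\zeta)\dd A_j(\zeta)\lesssim K_j(z,w).
\end{equation}
For $z,\zeta\in\D$ and $w\in\overline\D$,
\begin{equation}\label{mono}
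K_j(\zeta,w)\lesssim\frac{d(z,\zeta)}{1-|\zeta|}\,K_j(z,w).
\end{equation}
\end{lm}

\begin{proof}
In \eqref{JJ} put $r=d(z,w)$ and $t=d(z,\zeta)$. By symmetry it suffices to integrate over the set where $t\le d(w,\zeta)$. There $d(w,\zeta)\ge(r+t)/3$ and $1-|\zeta|^2\le2t$, so the integrand with respect to $\mathrm dA$ is $\lesssim t^{-1}(r+t)^{-1-\alpha_j}$. The set $\{\zeta: d(z,\zeta)\le2^{-i}\}$ has area at most $\pi4^{-i}$. The integral is therefore
\[
\lesssim\sum_{i\ge-1}2^{-i}(r+2^{-i})^{-1-\alpha_j}\lesssim K_j(z,w).
\]

In \eqref{mono} put $\lambda=d(z,\zeta)/(1-|\zeta|)\ge1$. Then $d(z,\zeta)\le\lambda\, d(\zeta,w)$, and so $d(z,w)\le2\lambda\, d(\zeta,w)$. Hence $K_j(\zeta,w)/K_j(z,w)$ is at most $(2\lambda)^{\alpha_j}$ if $\alpha_j>0$, and is $\lesssim1+\log2\lambda$ if $\alpha_j=0$.
\end{proof}

Condition (a) of the next lemma is the Senichkin--Vinogradov condition for the kernel $K_S$, averaged over $y$.

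\begin{lm}\label{l:test}
Let $\sigma$ be a locally finite positive measure on $\D^S$. Assume one of the following.
\begin{enumerate}
\item[(a)] There is a finite positive measure $\nu\ne0$ on $\overline\D{}^S$ such that for all $z\in\D^S$
\[
\int\Big(\int K_S(z,w)K_S(w,y)\dd\sigma(w)\Big)\dd\nu(y)\le\int K_S(z,y)\dd\nu(y).
\]
\item[(b)] $\int|u|^2\dd\sigma\le\|u\|^2$ for all $u\in\cD_S$.
\end{enumerate}
Then $\int(J_Sh)^2\dd\sigma\lesssim\int h^2\dd A_S$ for all $h\ge0$.
\end{lm}

\begin{proof}
By duality and \eqref{JJ} it suffices to show that
\[
I:=\iint K_S(z,w)a(z)a(w)\dd\sigma(z)\dd\sigma(w)\lesssim\int a^2\dd\sigma
\]
for bounded $a\ge0$ with compact support. In case (a) put $P=K_S\nu$, so that $K_S(P\sigma)\le P$. The estimate follows from the symmetry of $K_S$ and the inequality
\[
2a(z)a(w)\le a(z)^2\frac{P(w)}{P(z)}+a(w)^2\frac{P(z)}{P(w)} .
\]
In case (b), \eqref{energy} gives
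\[
I\asymp\int F_{a\sigma}\,a\dd\sigma\le\|F_{a\sigma}\|\,\|a\|_{L^2(\sigma)}\lesssim I^{1/2}\|a\|_{L^2(\sigma)} .\qedhere
\]
\end{proof}

Negative powers of a potential can be inserted into this estimate at no cost.

\begin{lm}\label{l:weighted}
Let $P$ be a potential on $\D^S$, and let $\tau$ be a positive measure on $\D^S$ with $K_S\tau\le P$. Then for $0\le\ell\le n$ and every holomorphic $v:\D^S\to H$,
\[
\int|v|^2P^{-2\ell-1}\dd\tau\lesssim\sum_{R\subset S}\int|\partial_Rv|^2P^{-2\ell}\dd A_S .
\]
\end{lm}

\begin{proof}
For $b\ge0$ and $v$ holomorphic in $\D$, expansion in power series shows that
\[
v(z)=\lim_{r\to1}\frac1\pi\int_{r\D}\frac{(1-|\zeta|^2)^b}{(1-z\bar\zeta)^{b+1}}\big((b+1)v(\zeta)+\zeta v'(\zeta)\big)\dd A(\zeta).
\]
Applying this in each variable $z_j$, $j\in S$, with $b=\ell+\alpha_j$, we obtain
\[
|v(z)|\lesssim\int J_S(z,\zeta)\prod_{j\in S}\Big(\frac{1-|\zeta_j|}{d(z_j,\zeta_j)}\Big)^{\ell}\sum_{R\subset S}|\partial_Rv(\zeta)|\dd A_S(\zeta).
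\]
By \eqref{mono} the product over $j$ is $\lesssim(P(z)/P(\zeta))^\ell$. Thus
\[
|v|P^{-\ell}\lesssim J_Sh,\qquad h=P^{-\ell}\sum_{R\subset S}|\partial_Rv| .
\]
It remains to note that $\sigma=\tau/P$ satisfies condition (a) of Lemma \ref{l:test}.
\end{proof}

\subsection{Proof of the domination (Theorem \ref{t:dom})}
Fix $f\in\cD(H)$ with $\|f\|\le1$. In this subsection $K=K_{[n]}$. We first choose the measure $\nu$.

\begin{lm}\label{l:choice}
There are a constant $C_0=C_0(n,\alpha)$ and a finite positive measure $\nu\neq0$ on $\overline\D{}^n$ with $\|F_\nu\|\le C_0$ that have the following property. The functions $P_\nu=K\nu$ and $G_\nu=(f,C_0^{-1}F_\nu)$ satisfy
\begin{equation}\label{self}
\int_{\D^S}K_S(z_S,\zeta)\,\frac{|\partial_SG_\nu(\zeta,z_{S^c})|^2}{P_\nu(\zeta,z_{S^c})}\dd A_S(\zeta)\le P_\nu(z)
\end{equation}
for all $S\subset[n]$ and $z\in\D^n$.
\end{lm}

\begin{proof}
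Let $\delta_0$ be the unit mass at the origin, and put $C_0=\|F_{\delta_0}\|+b$, where $b>0$ is fixed at the end. Let $X$ be the set of positive measures $\nu$ on $\overline\D{}^n$ of mass at least $1$ with $\|F_\nu\|\le C_0$.

For $z\in\D^n$, the values $P_\nu(z)>0$ and $\partial_SG_\nu(z)$ are affine weak$^*$ continuous functions of $\nu$. The mass of $\nu$ is a fixed multiple of $F_\nu(0)$, so it is bounded on $X$. By Fatou's lemma $X$ is closed. Hence $X$ is convex, weak$^*$ compact and metrizable.

Let $\Gamma_{S,z}(\nu)$ be the left side of \eqref{self} minus the right side. It is lower semicontinuous by Fatou's lemma, and it is convex because $(x,y)\mapsto|x|^2/y$ is convex for $y>0$. We check the hypothesis of Lemma \ref{l:minimax}.

A finite positive combination of these functions has the form
\[
\sum_S\int\Gamma_{S,z}\dd\tau_S(z),
\]
where the $\tau_S$ are finitely supported positive measures on $\D^n$ and $\tau=\sum_S\tau_S\neq0$. Take
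\[
\nu=\delta_0+t\tau,\qquad t=b/\|F_\tau\| .
\]
Then $\nu\in X$ and $\|G_\nu\|^2\le2$. By \eqref{energy}, the right sides of \eqref{self} contribute
\begin{equation}\label{right}
\int P_\nu\dd\tau\ge t\int K\tau\dd\tau\ge c_1t\|F_\tau\|^2=c_1b^2/t,
\end{equation}
where $c_1=c_1(n,\alpha)>0$.

To estimate the left sides, for $\zeta\in\D^S$ let $\tau_{S,\zeta}$ be the image of the measure $K_S(z_S,\zeta)\dd\tau_S(z)$ under the projection $z\mapsto z_{S^c}$. Then
\[
K_{S^c}(t\tau_{S,\zeta})(y)=tK\tau_S(\zeta,y)\le P_\nu(\zeta,y),\qquad y\in\D^{S^c}.
\]
Lemma \ref{l:weighted}, used in the variables $S^c$ with $\ell=0$, gives
\[
\int\frac{|\partial_SG_\nu(\zeta,y)|^2}{P_\nu(\zeta,y)}\dd\tau_{S,\zeta}(y)
\lesssim\frac1t\sum_{R\subset S^c}\int|\partial_{S\cup R}G_\nu(\zeta,y)|^2\dd A_{S^c}(y).
\]
Integrate against $\mathrm dA_S(\zeta)$ and sum over $S$. On the left we get exactly the total contribution of the left sides of \eqref{self}. On the right we get $\lesssim\|G_\nu\|^2/t$. So this contribution is at most $C_1/t$, where $C_1=C_1(n,\alpha)$ does not depend on $b$.

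Fix $b=(C_1/c_1)^{1/2}$. By \eqref{right} our combination is nonpositive at $\nu$, and Lemma \ref{l:minimax} completes the proof.
\end{proof}

Let $\nu$ be this measure, and write $F=F_\nu$, $P=P_\nu$, $G=G_\nu$. By \eqref{sector} we have $|F|\asymp P>0$, so $F$ has no zeros. Let $u\in\cD(H_1)$. By the Leibniz and chain rules, each derivative $\partial_R(F^{-1}u\otimes f)$ is a linear combination of terms
\[
F^{-\ell}\,\partial_{S_2}F\cdots\partial_{S_\ell}F\;\partial_{S_0}u\otimes\partial_{S_1}f,\qquad 1\le\ell\le n+1,
\]
with pairwise disjoint sets $S_0,\dots,S_\ell$. It is therefore enough to prove that
\begin{equation}\label{multi}
\int_{\D^n}|\partial_{S_0}u|^2\prod_{i=1}^\ell|\partial_{S_i}G|^2\,P^{-2\ell}\dd A_{[n]}\lesssim\|u\|^2
\end{equation}
for $0\le\ell\le n+1$ and all pairwise disjoint, possibly empty, sets $S_0,\dots,S_\ell$.

We argue by induction on $\ell$; the case $\ell=0$ is trivial. For $\ell\ge1$ put $S=S_\ell$ and
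\[
v=\partial_{S_0}u\otimes\partial_{S_1}G\otimes\dots\otimes\partial_{S_{\ell-1}}G .
\]
Fix $z_{S^c}$. By \eqref{self}, the measure $\mathrm d\tau=|\partial_SG|^2P^{-1}\dd A_S$ on $\D^S$ satisfies $K_S\tau\le P$. So Lemma \ref{l:weighted}, with $\ell-1$ in place of $\ell$, gives
\[
\int|v|^2|\partial_SG|^2P^{-2\ell}\dd A_S\lesssim\sum_{R\subset S}\int|\partial_Rv|^2P^{-2(\ell-1)}\dd A_S .
\]
Now integrate in $z_{S^c}$. The Leibniz rule distributes the elements of $R$ among $S_0,\dots,S_{\ell-1}$, and the enlarged sets are still pairwise disjoint. Hence the right side is controlled by integrals of the form \eqref{multi} with $\ell-1$ factors. This proves \eqref{multi} and Theorem \ref{t:dom}. \qed

\subsection{Multipliers acting on Sobolev spaces}
For Theorem \ref{t:div} we need to multiply functions that are not holomorphic.

\begin{lm}\label{l:emb}
Let $\Phi\in\cM(H)$ with $\|\Phi\|_\cM\le1$, let $S\subset[n]$, and let $y\in\D^{S^c}$. If $v:\D^S\to H_1$ has continuous derivatives $\nabla_Rv$ for all $R\subset S$, then
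\[
\int_{\D^S}|v|^2|\partial_S\Phi(\cdot,y)|^2\dd A_S\lesssim\sum_{R\subset S}\int_{\D^S}|\nabla_Rv|^2\dd A_S .
\]
\end{lm}

\begin{proof}
\emph{Step 1. Fixing variables does not increase the multiplier norm.} Let $\kappa$ be the reproducing kernel of $\cD_{S^c}$ at $y$ for our norm, and let $u\in\cD_S$. Evaluating $(u\otimes\kappa)\Phi$ at $y$ gives $\|\kappa\|^2u\,\Phi(\cdot,y)$. This evaluation has norm $\|\kappa\|$, so $\|u\,\Phi(\cdot,y)\|\le\|u\|$. The same argument applies to multipliers of any $\cD_R$. In particular $|\Phi|\le1$. From now on we write $\Phi$ for $\Phi(\cdot,y)$.

\emph{Step 2. Holomorphic functions.} We claim that for every $S$ and every $H$-valued multiplier $\Psi$ of $\cD_S$ of norm at most $1$,
\begin{equation}\label{carl}
\int|u|^2|\partial_S\Psi|^2\dd A_S\lesssim\|u\|^2,\qquad u\in\cD_S .
\end{equation}
This is trivial for $S=\varnothing$, and we use induction on $|S|$. Write
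\[
u\,\partial_S\Psi=\partial_S(u\Psi)-\sum_{R\subsetneq S}\partial_{S\setminus R}u\;\partial_R\Psi .
\]
The first term has $L^2(A_S)$ norm at most $\|u\|$. In each of the others fix $z_{S\setminus R}$, apply Step 1 and the induction hypothesis in the variables $R$, and then integrate in $z_{S\setminus R}$. This proves \eqref{carl}.

\emph{Step 3. A pointwise bound.} Fix a smooth $\rho\ge0$ with integral $1$, supported in $\frac12\D$. For $v\in C^1(\D)$, write $v(z)-v(w)$ as an integral over the segment from $z$ to $w$, and average against $\rho(w)$. This gives
\begin{equation}\label{rep}
v(z)=\int\rho v\dd A+\int\Omega(z,\zeta)\cdot\operatorname{grad}v(\zeta)\dd A(\zeta),
\end{equation}
where $\Omega(z,\zeta)=(z-\zeta)\int_0^1\rho\big(z+(\zeta-z)/t\big)t^{-3}\dd t$ is viewed as a vector in $\R^2$.

We have $|\Omega|\lesssim|z-\zeta|^{-1}$. Moreover, $\Omega=0$ unless $\zeta=(1-t)z+tw$ for some $t\in[0,1]$ and $|w|\le1/2$. For such $\zeta$ we have $1-|\zeta|\ge t/2$ and $|z-\zeta|\le3t/2$, so
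\[
d(z,\zeta)\le1-|\zeta|^2+|z-\zeta|\le5(1-|\zeta|).
\]
If $|z-\zeta|\ge(1-|z|)/2$, then also $d(z,\zeta)\le1-|z|^2+|z-\zeta|\le5|z-\zeta|$. Consequently, both kernels in \eqref{rep} are dominated by the kernel, with respect to $\mathrm dA$, of the operator $J_j+E_j$, where
\[
E_jh(z)=\int_{|\zeta-z|<(1-|z|)/2}\frac{h(\zeta)}{|z-\zeta|}\dd A(\zeta).
\]
In this integral $1-|\zeta|\asymp1-|z|$. Schur's test with constant test functions therefore shows that
\begin{equation}\label{local}
\int(1-|z|)^{-2}(E_jh)^2\dd A_j\lesssim\int h^2\dd A_j .
\end{equation}
Applying \eqref{rep} in each variable to the function $v$ of the lemma, we obtain
\[
|v|\lesssim\sum_{R\subset S}J_RE_{S\setminus R}h,\qquad h=\sum_{B\subset S}|\nabla_Bv| .
\]
Here $J_R$ acts in the variables $R$, and $E_{S\setminus R}=\prod_{j\in S\setminus R}E_j$ acts in the others.

\emph{Step 4. Conclusion.} Fix $R\subset S$ and $z_{S\setminus R}$. By Step 1 and Cauchy's formula on the circles of radii $(1-|z_j|)/2$,
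\[
\Psi=\prod_{j\in S\setminus R}(1-|z_j|)\;\partial_{S\setminus R}\Phi(\cdot,z_{S\setminus R})
\]
is a multiplier of $\cD_R$ of norm at most $2^n$. By \eqref{carl} and Lemma \ref{l:test}(b),
\[
\int(J_RE_{S\setminus R}h)^2|\partial_S\Phi|^2\dd A_R\lesssim\prod_{j\in S\setminus R}(1-|z_j|)^{-2}\int(E_{S\setminus R}h)^2\dd A_R .
\]
Integrate in $z_{S\setminus R}$, use \eqref{local} in each of these variables, and sum over $R$.
\end{proof}

For $B\subset[n]$ let $X_B(H)$ be the completion of the $H$-valued functions of class $C^n$ near $\overline\D{}^n$ in the norm
\[
\|v\|_B^2=\sum_{R\subset B}\int_{\D^n}|\nabla_Rv|^2\dd A_{[n]} .
\]
Let $W_j$ be the completion of $C^\infty(\overline\D)$ in the norm $\big(\int(|v|^2+|\nabla v|^2)\dd A_j\big)^{1/2}$. Then $X_B(H)$ is the Hilbert tensor product of $H$, the spaces $W_j$ for $j\in B$, and the spaces $L^2(A_j)$ for $j\notin B$.

\begin{lm}\label{l:module}Let $\Phi$ be holomorphic near $\overline\D{}^n$, with values in $H$ and $\|\Phi\|_\cM\le2$. Let $\Theta$ be a map of class $C^n$, in the real sense, from $H$ to the bounded operators from $H_1$ to $H_2$. Assume that its derivatives of orders $0,\dots,n$ have norms at most $1$ on the ball $\{|x|\le2\}$. Then
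\[
\|\Theta(\Phi)v\|_B\lesssim\|v\|_B,\qquad v\in X_B(H_1).
\]
\end{lm}

\begin{proof}
We may assume that $v$ is of class $C^n$. For $R\subset B$, the Leibniz and chain rules bound $|\nabla_R(\Theta(\Phi)v)|$ by a sum of terms $|\nabla_{S_0}v|\prod_{i=1}^\ell|\partial_{S_i}\Phi|$, with $\ell\le n$ and pairwise disjoint $S_i\subset B$. We claim that each such term has $L^2(A_{[n]})$ norm $\lesssim\|v\|_B$. This is clear for $\ell=0$. For $\ell\ge1$, apply Lemma \ref{l:emb} to $\Phi/2$, in the variables $S_\ell$, with the function
\[
\nabla_{S_0}v\otimes\partial_{S_1}\Phi\otimes\dots\otimes\partial_{S_{\ell-1}}\Phi .
\]
As in the proof of \eqref{multi}, the Leibniz rule then leaves only terms of the same form with $\ell-1$ factors, and induction finishes the proof.
\end{proof}

\subsection{Proof of the division (Theorem \ref{t:div})}
Rotations of the variables act unitarily on $\cD$. For $r<1$ the dilations $\phi(rz)$ and $g(rz)$ are Poisson averages of rotations of $\phi$ and $g$, so they satisfy the same hypotheses. If we find uniformly bounded solutions $u_r$ for the dilations, any weak limit point of $u_r$ as $r\to1$ solves the original problem. So we assume that $\phi$ and $g$ are holomorphic near $\overline\D{}^n$.

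\subsubsection{The $\db$ complex}
Consider the spaces of $(0,q)$-forms
\[
\cX^q(H)=\bigoplus_{|S|=q}X_{S^c}(H)\dd\bar z_S,\qquad \cX^{n+1}(H)=0 .
\]
With the differential $\db$ they form the tensor product of $H$ and the $n$ two-term complexes $\db:W_j\to L^2(A_j)$. In particular $\db:\cX^q(H)\to\cX^{q+1}(H)$ is bounded.

The kernel of $\db$ in $W_j$ is $\cD_{\{j\}}$. For $h\in C_c^\infty(\D)$ let
\[
T_jh(z)=\frac1\pi\int\frac{h(\zeta)}{z-\zeta}\dd A(\zeta).
\]
This function is smooth and $\db T_jh=h$. Its derivative $\partial T_jh$ is the Beurling transform of $h$, and on $\D$ the function $|T_jh|$ is dominated by the Hardy--Littlewood maximal function of $h$. Since $0\le\alpha_j<1$, the weight $\min(1,|1-|z||)^{\alpha_j}$ satisfies Muckenhoupt's $A_2$ condition on $\C$. The maximal function and the Beurling transform are bounded on $L^2$ with any such weight \cite{CF}. So $T_j$ extends to a bounded right inverse $L^2(A_j)\to W_j$ of $\db$.

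It follows that $W_j\to L^2(A_j)$ is the direct sum of the complex $\cD_{\{j\}}\to0$ and the isomorphism $T_jL^2(A_j)\to L^2(A_j)$. Expanding the tensor product, we write $\cX^\bullet(H)$ as a direct sum of $2^n$ complexes. One of them is $\cD(H)$, placed in degree $0$. Each of the others has an isomorphism as a tensor factor, and the corresponding $T_j$, with the usual signs, is a bounded contracting homotopy for it. We conclude the following.
\begin{enumerate}
\item[(i)] The closed elements of $\cX^0(H)$ are the functions in $\cD(H)$, with the same norm.
\item[(ii)] If $q\ge1$ and $\eta\in\cX^q(H)$ is closed, then $\eta=\db\xi$ for some $\xi\in\cX^{q-1}(H)$ with $\|\xi\|\lesssim\|\eta\|$.
\end{enumerate}

\subsubsection{The Koszul complex}
Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On $\ell^2\oplus\C$ define
\[
\gamma_0(x,y)=y^{n+2}\,\chi\big(|y|^2/|x|^2\big)\,\frac{\bar x}{|x|^2},\qquad \gamma_0(0,y)=0 .
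\]
This map is smooth away from the origin. For $m\le n+1$ its derivative of order $m$ has norm $\lesssim|(x,y)|^{n+1-m}$. Hence it is of class $C^n$ everywhere. Put $\gamma=\gamma_0(\phi,g)$. Since $|g|\le|\phi|$, we have $\phi\cdot\gamma=g^{n+2}$.

Let $\Lambda^q$ be the $q$th Hilbert exterior power of $\ell^2$. Let $\iota:\Lambda^{q+1}\to\Lambda^q$ be contraction with $\phi(z)$ under the bilinear pairing, with $\iota=0$ on $\Lambda^0$. Then
\[
\iota^2=0,\qquad \iota(\gamma\wedge\omega)+\gamma\wedge\iota\omega=g^{n+2}\omega .
\]
We let $\iota$ and $\gamma\wedge$ act on the coefficients of differential forms. Contraction with a vector $x$ and exterior multiplication by $x$ both have norm at most $|x|$. So Lemma \ref{l:module}, with $\Phi=(\phi,g)$, shows that $\iota$, $\gamma\wedge$ and multiplication by $g$ have norms $\lesssim1$ on the spaces $\cX^q(\Lambda^m)$. As $\phi$ and $g$ are holomorphic, $\iota$ and multiplication by $g$ commute with $\db$.

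Put $N_q=(n+2)(n+1-q)$. We prove the following statement by downward induction on $q=n+1,n,\dots,0$.
\begin{quote}
If $\omega\in\cX^q(\Lambda^q)$ satisfies $\db\omega=0$ and $\iota\omega=0$, then there is $\eta\in\cX^q(\Lambda^{q+1})$ with $\db\eta=0$, $\iota\eta=g^{N_q}\omega$ and $\|\eta\|\lesssim\|\omega\|$.
\end{quote}

For $q=n+1$ there is nothing to prove. Let $q\le n$, and put $\eta_0=\gamma\wedge\omega$, so that $\iota\eta_0=g^{n+2}\omega$. The form $\omega'=\db\eta_0\in\cX^{q+1}(\Lambda^{q+1})$ is closed, and $\iota\omega'=\db(g^{n+2}\omega)=0$. By the induction hypothesis, $g^{N_{q+1}}\omega'=\iota\eta'$ for a closed form $\eta'\in\cX^{q+1}(\Lambda^{q+2})$. By (ii), $\eta'=\db\xi$ with $\xi\in\cX^q(\Lambda^{q+2})$. Set
\[
\eta=g^{N_{q+1}}\eta_0-\iota\xi .
\]
Then $\db\eta=g^{N_{q+1}}\omega'-\iota\eta'=0$ and $\iota\eta=g^{N_{q+1}+n+2}\omega=g^{N_q}\omega$. All the operations used are bounded, so $\|\eta\|\lesssim\|\omega\|$. This completes the induction.

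Finally, take $q=0$ and $\omega=F$. By (i), the resulting $u=\eta$ belongs to $\cD(\ell^2)$. It satisfies $\phi\cdot u=g^NF$ and $\|u\|\lesssim\|F\|$. This proves Theorem \ref{t:div}, and with it Theorems \ref{t:ideal} and \ref{t:corona}. \qed

\end{document}
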